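\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}

\title{On the sixth moment of a holomorphic cusp form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Random wave model, $L^p$-norm, Kloosterman sums, Sali\'e sums, hyperdeterminant}
\subjclass[2020]{11F11, 11F30, 11L05}

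\begin{abstract}
We evaluate with a power saving the sixth moment of $y^{k/2}f(z)$ on average over Hecke cusp forms $f$ of level one and weight $k \asymp K$. On compact sets it has the Gaussian value $6$. On the whole modular surface the cusp adds an explicit positive constant.
\end{abstract}

\maketitle

\section{Introduction}

The random wave model predicts that an automorphic form of large eigenvalue or large weight has Gaussian values, and moments are the natural way to test this. For Hecke eigenforms the second moment is the subject of quantum unique ergodicity. The fourth moment can be written as a mean value of triple product $L$-functions and has been studied intensively; for Maa{\ss} forms see \cite{BK, Ki, RW}. No period formula of this kind is known for the sixth moment. As far as we are aware, no asymptotic formula for it has been obtained for cusp forms on the modular surface, either individually or on average.

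Here we consider holomorphic forms for $\Gamma = SL_2(\ZZ)$. We equip $\Gamma\backslash\HH$ with the probability measure $d\mu = \frac{3}{\pi} y^{-2} dx\, dy$. Let $\mathcal{B}_k$ be a Hecke basis of the cusp forms of even weight $k$, normalized so that $F(z) = y^{k/2}f(z)$ satisfies $\|F\|_2 = 1$. The Gaussian moments conjecture \cite[Conjecture 1.1]{Hu} asserts that
\begin{equation}\label{conj}
  \int_{\Omega} |F|^{2a} d\mu \longrightarrow a!\, \mu(\Omega), \qquad k \rightarrow \infty,
\end{equation}
for every $a \in \NN$ and every compact $\Omega \subset \Gamma\backslash\HH$ whose boundary has measure zero. The case $a=1$ is the theorem of Holowinsky and Soundararajan \cite{HS}. For $a=2$, Blomer, Khan and Young \cite{BKY} conjectured $\|F\|_4^4 \rightarrow 2$ and proved $\|F\|_4^4 \ll k^{1/3+\varepsilon}$. Khan \cite{Kh} established their conjecture on average over $f$ and $k$, and Liu \cite{Liu} shortened the average over $k$.

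The exponent $6$ is critical. Because of peaks high in the cusp one has $\|F\|_{\infty} = k^{1/4+o(1)}$ \cite{Xi} and $\|F\|_p \gg k^{1/4 - 3/(2p) - \varepsilon}$ \cite{BKY}, so all higher global moments diverge. Interpolation gives
\begin{equation}\label{trivial}
  \|F\|_6^6 \leq \|F\|_{\infty}^2 \|F\|_4^4 \ll k^{5/6+\varepsilon},
\end{equation}
whereas Zenz \cite{Ze} conjectured the bound $k^{\varepsilon}$. Guo and Li \cite{GL} recently showed that $\|F\|_6^6$ does not tend to $6$, since forms with exceptionally small $L(1, \mathrm{sym}^2 f)$ satisfy $\|F\|_6 \gg (\log\log k)^{1/2}$. We determine the mean value of the sixth moment, both locally and globally.

\begin{theorem}\label{thm1}
There is an absolute constant $\delta > 0$ with the following property. Let $w \geq 0$ be a smooth function with support in $[1,2]$ and integral $1$. Let $\psi$ be a smooth function on $\Gamma\backslash\HH$ that takes a constant value $\psi(\infty)$ near the cusp. Then
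\begin{displaymath}
  \frac{2}{K}\sum_{k \text{ {\rm even}}} w\Bigl(\frac{k-1}{K}\Bigr) \frac{12}{k-1} \sum_{f \in \mathcal{B}_k} \int_{\Gamma\backslash\HH} \psi |F|^6 d\mu = 6 \int_{\Gamma\backslash\HH} \psi\, d\mu + C \psi(\infty) + O_{w, \psi}(K^{-\delta}),
\end{displaymath}
where
\begin{displaymath}
  C = \frac{\pi^3}{6\sqrt{3}} \prod_p \frac{2}{\pi}\int_0^{\pi} \Bigl(1 - \frac{1}{p}\Bigr)^2 \Bigl|1 - \frac{e^{2i\phi}}{p}\Bigr|^4 \sum_{\nu=0}^{\infty} \frac{1}{p^{2\nu}}\Bigl(\frac{\sin (\nu+1)\phi}{\sin \phi}\Bigr)^6 \sin^2\phi \, d\phi > 0.
\end{displaymath}
\end{theorem}

Since $|\mathcal{B}_k| = k/12 + O(1)$, this is the natural average, without harmonic weights. Approximating characteristic functions from above and below, we obtain the case $a=3$ of \eqref{conj} on average.

\begin{cor}
Let $\Omega$ be as in \eqref{conj}. As $K \rightarrow \infty$, we have
\begin{displaymath}
  \frac{2}{K} \sum_{\substack{K \leq k \leq 2K\\ k \text{ {\rm even}}}} \frac{1}{|\mathcal{B}_k|} \sum_{f \in \mathcal{B}_k} \int_{\Omega} |F|^6 d\mu \longrightarrow 6\mu(\Omega).
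\end{displaymath}
The same average of $\|F\|_6^6$ tends to $6 + C$.
\end{cor}

Thus the global sixth moment fails to be Gaussian even in the mean, and the entire excess sits at the cusp. It comes from the peaks at $y = k/(4\pi n)$ with $n$ small. On the other hand, the proportion of forms with $\|F\|_6 \geq A$ is $O(A^{-6})$, so the large values found in \cite{GL} are rare.\\

We describe the method informally. As in \cite[Section 3]{BKY} we start from the Fourier expansion. The Petersson formula and the sum over $k$ lead to an off-diagonal term of the shape
\begin{equation}\label{sketch}
  \frac{1}{K^{7/2}} \sum_{c \ll K} \sum_{n_1+n_2+n_3 = n_1'+n_2'+n_3'} \frac{S(m, m', c)}{c^{1/2}} \cos\frac{2\pi(m+m')}{c},
\end{equation}
up to a slowly varying phase. Here $m = n_1n_2n_3$ and $m' = n_1'n_2'n_3'$, and the six variables are of size $K$ and within $K^{1/2}$ of each other. Weil's bound gives $K^{1/2+\varepsilon}$. A large sieve argument for each modulus gives $K^{\varepsilon}$, which is still as large as the main term.

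To go further we need cancellation between different moduli. We fix the differences $d_i = n_i' - n_i$ and apply Poisson summation in $n_1, n_2, n_3$. It is familiar from \cite{CI, IM} that the oscillation of the Bessel function can simplify the resulting character sum. In our case a four-dimensional exponential sum collapses to a Sali\'e sum, whose argument is a hyperdeterminant in the $d_i$ and the dual variables (Lemma \ref{salie}). Sali\'e sums cancel in the modulus for almost all arguments, and the hyperdeterminant takes enough distinct values to exploit this (Lemma \ref{values}). There remains the zero frequency, which is as large as the main term for each of the two exponentials in the cosine. Its two halves cancel because a Weber--Schafheitlin integral vanishes. We have not tried to optimize $\delta$.\\

Sections \ref{fourier}--\ref{counting} and \ref{weights} collect the tools: Fourier expansions, values of symmetric square $L$-functions, character sums, two counting problems and averages of Bessel functions. In Section \ref{main} we reduce Theorem \ref{thm1} to a twisted mean value and apply the Petersson formula. The diagonal is evaluated in Section \ref{diagonal}, and the off-diagonal is estimated in Section \ref{off}.

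\section{Fourier expansions}\label{fourier}

Throughout, $K$ is large and $\kappa = k-1 \in [K, 2K]$. The number $\varepsilon > 0$ is arbitrarily small and may change from line to line. A quantity is negligible if it is $O_A(K^{-A})$ for all $A$.

For $f \in \mathcal{B}_k$ we write $L_f = L(1, \mathrm{sym}^2 f)$. Then (see \cite[Section 2.1]{BKY})
\begin{displaymath}
  f(z) = a_f \sum_{n \geq 1} \lambda_f(n) (4\pi n)^{\kappa/2} e(nz), \qquad |a_f|^2 = \frac{2\pi^3}{3\Gamma(k) L_f}.
\end{displaymath}
We have $\lambda_f(n) \ll n^{\varepsilon}$ by Deligne's theorem and $L_f = k^{o(1)}$ by \cite{HL}. The Petersson formula reads
\begin{equation}\label{pet}
  \frac{2\pi^2}{\kappa} \sum_{f \in \mathcal{B}_k} \frac{\lambda_f(m)\lambda_f(m')}{L_f} = \delta_{m = m'} + 2\pi i^{-k} \sum_{c \geq 1} \frac{S(m, m', c)}{c} J_{\kappa}\Bigl(\frac{4\pi\sqrt{mm'}}{c}\Bigr).
\end{equation}
For $\bg = (g_0, g_1, g_2, g_3) \in \NN^4$ we always put $g = g_0g_1g_2g_3$. The Hecke relation for three factors is
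\begin{equation}\label{hecke}
  \lambda_f(n_1)\lambda_f(n_2)\lambda_f(n_3) = \sum_{\substack{\bg\\ (g/g_i) \mid n_i \ (i = 1, 2, 3)}} \mu(g_0) \lambda_f\Bigl(\frac{n_1n_2n_3}{g^2}\Bigr).
\end{equation}
To see this, apply the usual relation twice. A divisor of a product $ab$ is uniquely of the form $g_2g_1$ with $g_2 \mid a$, $g_1 \mid b$ and $(g_1, a/g_2) = 1$, and the last condition is removed by M\"obius inversion.

For a triple $\bn = (n_1, n_2, n_3)$ let $s(\bn) = n_1+n_2+n_3$ and $P(\bn) = n_1n_2n_3$. If the entries are positive, let
\begin{displaymath}
  \theta(\bn) = \frac{1}{2}\log\frac{s(\bn)^3}{27P(\bn)} \geq 0.
\end{displaymath}
We note that
\begin{equation}\label{close}
  \theta(\bn) \ll K^{\varepsilon - 1} \quad \text{implies} \quad n_i = \tfrac{1}{3}s(\bn)\bigl(1 + O(K^{\varepsilon - 1/2})\bigr).
\end{equation}
The Fourier coefficients of $f^3$ are $a_f^3(4\pi s/3)^{3\kappa/2}T_f(s)$, where
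\begin{displaymath}
  T_f(s) = \sum_{\bn \in \NN^3,\, s(\bn) = s} \lambda_f(n_1)\lambda_f(n_2)\lambda_f(n_3) e^{-\kappa\theta(\bn)}.
\end{displaymath}

We call a pair $(h, V)$ \emph{admissible} if $h$ is an integer with $|h| \leq K^{\varepsilon}$, and $V$ is a smooth function on $[0, \infty)$ with support in $[0, 21]$ and bounded derivatives which is constant on a fixed neighbourhood of $0$. If $h \neq 0$, we require this constant to be $0$. We define
\begin{displaymath}
  Q_f(h, V) = \sum_{s \geq 1} \frac{T_f(s)T_f(s+h)}{s^2} V\Bigl(\frac{s}{\kappa}\Bigr).
\end{displaymath}
We fix an admissible $(0, V^{\ast})$ with $V^{\ast} \geq 0$ and $V^{\ast} = 1$ on $[0, 20]$, and write $Q_f^{\ast} = Q_f(0, V^{\ast})$.

\begin{lemma}\label{unfold}
We have $Q_f^{\ast} \ll K^{5/6+\varepsilon}$. For $\psi$ as in Theorem \ref{thm1} there are admissible pairs $(h, V_h)$ with $V_0(0) = \psi(\infty)$, $\int V_0 = \frac{1}{4}\int \psi \, d\mu$ and $Q_f(h, V_h) \ll Q_f^{\ast}$ such that
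\begin{displaymath}
  \int_{\Gamma\backslash\HH} \psi |F|^6 d\mu = \frac{\pi^5}{4\sqrt{3}\, L_f^3} \sum_{|h| \leq K^{\varepsilon}} Q_f(h, V_h) + O\bigl(K^{\varepsilon - 1/2}(1 + Q_f^{\ast})\bigr).
\end{displaymath}
\end{lemma}

\textbf{Proof.} Let $\phi$ be bounded and supported away from $0$. With $\sigma = s + h/2$, the Fourier expansion gives
\begin{equation}\label{exact}
\begin{split}
  &\int_0^{\infty}\!\!\int_0^1 \phi(y)e(hx)|F|^6 d\mu \\
  &= \frac{\gamma_k}{L_f^3} \sum_s \frac{T_f(s)T_f(s+h)}{\sigma^2} \Bigl(1 - \frac{h^2}{4\sigma^2}\Bigr)^{3\kappa/2} \int_0^{\infty} \phi\Bigl(\frac{t}{4\pi\sigma}\Bigr) \frac{t^{3k-2}e^{-t}}{\Gamma(3k-1)} dt,
\end{split}
\end{equation}
where by Stirling's formula
\begin{displaymath}
  \gamma_k = \frac{\pi^6}{18} \cdot \frac{\Gamma(3k-1)}{27^{\kappa}\Gamma(k)^3} = \frac{\pi^5}{4\sqrt{3}} + O\Bigl(\frac{1}{K}\Bigr).
\end{displaymath}
The $t$-integral is taken against a probability measure with mean and variance $3k-1$. Choosing $h=0$ and for $\phi$ the characteristic function of $y \geq 1/200$, we find $Q_f^{\ast} \ll L_f^3\|F\|_6^6$. The first claim follows from \eqref{trivial}.

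Let $\omega \geq 0$ be smooth with $\omega(y) = 0$ for $y \leq 1/2$ and $\omega(y) = 1$ for $y \geq \sqrt{3}/2$, and expand
\begin{displaymath}
  \psi(z)\omega(y)\Bigl(\sum_{\gamma \in \Gamma_{\infty}\backslash\Gamma} \omega(\Im \gamma z)\Bigr)^{-1} = \sum_{h \in \ZZ} \phi_h(y)e(hx).
\end{displaymath}
By unfolding, $\int \psi|F|^6d\mu$ is the sum over $h$ of \eqref{exact} with $\phi = \phi_h$. The $\phi_h$ and their derivatives decay rapidly in $h$, so $|h| > K^{\varepsilon}$ is negligible. For large $y$ we have $\phi_h(y) = \delta_{h=0}\psi(\infty)$. Hence $V_h(u) = \phi_h(3/(4\pi u))$, which is supported in $[0, 1]$, has the stated properties.

The $t$-integral is $O(e^{-\sigma})$ for $\sigma \geq 10K$, and otherwise it equals $V_h(s/\kappa) + O(K^{-1/2})$. If $h \neq 0$ and $V_h(s/\kappa) \neq 0$, then $s \asymp K$, and $\sigma^{-2}(1 - h^2/(4\sigma^2))^{3\kappa/2} = s^{-2}(1 + O(K^{\varepsilon-1}))$. Since $\sigma^2 \geq s(s+h)$, Cauchy's inequality bounds the error terms as claimed. \qed

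\section{Symmetric square $L$-functions}

Let $\XX(p)$, for $p$ prime, be independent random variables with the Sato--Tate distribution on $[-2, 2]$, and define $\XX(n)$ by the Hecke relations. Then $\XX(n) \ll n^{\varepsilon}$ and $\EE[\XX(m)\XX(m')] = \delta_{m=m'}$. Let
\begin{displaymath}
  \LL = \prod_p \LL_p, \qquad \LL_p^{-1} = 1 - \frac{\XX(p^2)}{p} + \frac{\XX(p^2)}{p^2} - \frac{1}{p^3}.
\end{displaymath}
Since $\EE[\LL_p^r] = 1 + O_r(p^{-2})$ for all $r \in \ZZ$, the product and its reciprocal converge in every $L^r$ with $r < \infty$. Moreover
\begin{equation}\label{L2}
  \EE[\LL] = \zeta(2), \qquad \EE\Bigl|\frac{\LL}{\zeta(2)} - \sum_{d \leq D} \frac{\XX(d^2)}{d}\Bigr|^2 = \sum_{d > D}\frac{1}{d^2} \ll \frac{1}{D}.
\end{equation}

The Petersson formula accounts for only one of the three factors $L_f^{-1}$ in Lemma \ref{unfold}. We remove the others by a zero density theorem, as in \cite{Kh}.

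\begin{lemma}\label{approx}
There is an absolute constant $\eta_0 > 0$ such that for $1 \leq \Lambda \leq K$ one can find numbers $\beta(\ell) \ll \Lambda^{\varepsilon}$, independent of $k$, with
\begin{displaymath}
  L_f^{-2} = \sum_{\ell \leq \Lambda} \beta(\ell)\lambda_f(\ell^2) + O(K^{\varepsilon}\Lambda^{-\eta_0})
\end{displaymath}
for all but $O(K^{1/10})$ forms $f \in \mathcal{B}_k$, and
\begin{displaymath}
  \EE\Bigl|\LL^{-2} - \sum_{\ell \leq \Lambda}\beta(\ell)\XX(\ell^2)\Bigr|^2 \ll \Lambda^{-1/2}.
\end{displaymath}
\end{lemma}

\textbf{Proof.} Write $L(s, \mathrm{sym}^2f)^{-2} = \sum \mathfrak{b}_f(n)n^{-s}$. The Euler product shows that $\mathfrak{b}_f(n)$ is a linear combination of the $\lambda_f(\ell^2)$ with $\ell \mid n$, whose coefficients are $O(n^{\varepsilon})$ and independent of $f$. We define $\beta(\ell)$ by collecting terms in $\sum_{n \leq \Lambda}\mathfrak{b}_f(n)/n$.

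By a theorem of Lau and Wu \cite[(1.11)]{LW}, if $\eta_0$ is small enough, then for all but $O(k^{1/10})$ forms $L(s, \mathrm{sym}^2 f)$ has no zeros in $\Re s \geq 1 - 2\eta_0$, $|\Im s| \leq 2k^{\eta_0}$. For these forms the Borel--Carath\'eodory and three circles theorems give $L(s, \mathrm{sym}^2 f)^{-1} \ll k^{\varepsilon}$ in $\Re s \geq 1 - \eta_0$, $|\Im s| \leq k^{\eta_0}$. The first claim now follows from Perron's formula, truncated at height $k^{\eta_0}$.

If $\mathfrak{b}(n)$ is the random analogue of $\mathfrak{b}_f(n)$, the second expression is at most $\Lambda^{-1/2}\sum_{n, n'}|\EE[\mathfrak{b}(n)\mathfrak{b}(n')]|(nn')^{-3/4}$. The Euler product of this series converges because $\EE[\mathfrak{b}(p)] = 0$. \qed

\section{Character sums}

Let $c$ be odd and squarefree, let $(\xi, c) = 1$, and let $\bd, \bj \in \ZZ^3$. The complete sum that we shall meet is
\begin{displaymath}
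  \mathcal{C}(\bd, \bj; \xi, c) = \sum_{\bn \, (c)} S\bigl(\xi P(\bn), \xi P(\bn+\bd), c\bigr)\, e\Bigl(\frac{\xi(P(\bn) + P(\bn+\bd) + \bj\cdot\bn)}{c}\Bigr).
\end{displaymath}
Put
\begin{displaymath}
  J_1 = j_1 + d_2d_3, \qquad J_2 = j_2 + d_1d_3, \qquad J_3 = j_3 + d_1d_2,
\end{displaymath}
and let $G$ be the following product of greatest common divisors, which may be $0$:
\begin{displaymath}
  G = (j_1, j_2, j_3)(J_1, J_2)(J_1, J_3)(J_2, J_3).
\end{displaymath}
Finally let
\begin{displaymath}
\begin{split}
  \Delta(\bd, \bj) &= (2P(\bd) + \bd\cdot\bj)^2 - 4J_1J_2J_3 \\
  &= \sum_i d_i^2j_i^2 - 2\sum_{i < i'} d_ij_id_{i'}j_{i'} - 4j_1j_2j_3.
\end{split}
\end{displaymath}
This is Cayley's hyperdeterminant of a $2 \times 2\times 2$ array with opposite entries $0$ and $-1$. We express $\mathcal{C}$ through the Sali\'e sums
\begin{displaymath}
  W(\Delta; \xi, c) = \sum_{\nu^2 \equiv \Delta \, (c)} e\Bigl(\frac{\bar{2}\xi\nu}{c}\Bigr).
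\end{displaymath}
The computation is related to the self-duality of the phase $x_1x_2x_3/x_0$ under the Fourier transform, for which see \cite{EKP}.

\begin{lemma}\label{salie}
a) We have
\begin{displaymath}
  \mathcal{C}(\bd, \bj; \xi, c) = c^2 e\Bigl(-\frac{\bar{2}\xi\,\bd\cdot\bj}{c}\Bigr) \sum_{c_2c_3 = c} R(\bd, \bj; \xi\bar{c}_3, c_2)\, W(\Delta(\bd, \bj); \xi\bar{c}_2, c_3),
\end{displaymath}
where $R(\bd, \bj; \xi, c)$ depends on $\xi$ only modulo $c$ and satisfies
\begin{displaymath}
  R(\bd, \bj; \xi, c) \ll c^{\varepsilon}\min\Bigl((c, G), \frac{(c, J_1J_2J_3)(c, G)^2}{c}\Bigr).
\end{displaymath}
In particular $\mathcal{C}(\bd, \bj; \xi, c) \ll c^{2+\varepsilon}(c, G)$.

b) We have
\begin{displaymath}
  \mathcal{C}(\bd, \mathbf{0}; \xi, c) = c^3\sum_{c_2c_3 = c}R_0(\bd; \xi\bar{c}_3, c_2),
\end{displaymath}
where $R_0(\bd; \xi, c) \ll c^{\varepsilon-1}(c, P(\bd))$ depends on $\xi$ only modulo $c$, and $R_0(\bd; -\xi, c) = \overline{R_0(\bd; \xi, c)}$.
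\end{lemma}

\textbf{Proof.} Both $\mathcal{C}$ and $W$ are twisted multiplicative: the value at $(\xi, c'c'')$ is the product of the values at $(\xi\overline{c''}, c')$ and $(\xi\overline{c'}, c'')$. For a prime $p$ write $\mathbf{e}(x) = e(\xi x/p)$ and define
\begin{displaymath}
  R = p^{-2}\mathbf{e}(\bd\cdot\bj/2)\,\mathcal{C} - W, \qquad R_0 = p^{-3}\mathcal{C}(\bd, \mathbf{0}; \xi, p) - 1.
\end{displaymath}
We extend $R$ and $R_0$ by twisted multiplicativity. Then the two identities hold, and it remains to prove the bounds at primes.

Open the Kloosterman sum. The phase is $(a+1)P(\bn) + (\bar{a}+1)P(\bn+\bd) + \bj\cdot\bn$, and $a = -1$ contributes $p^3\delta_{\bj \equiv \mathbf{0}}$. For the other terms we write
\begin{displaymath}
  a = \frac{1+t}{1-t} \quad (t \neq \pm 1), \qquad \bn = \bx - \frac{1-t}{2}\bd.
\end{displaymath}
With $M = 2P(\bd) + \bd\cdot\bj$ the phase becomes
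\begin{displaymath}
  \frac{4x_1x_2x_3}{1-t^2} + J_1x_1 + J_2x_2 + J_3x_3 + \frac{tM - \bd\cdot\bj}{2}.
\end{displaymath}
Summing over $x_1$ first, we see that the sum over $\bx$, without the last term of the phase, equals
\begin{displaymath}
  p\sum_{x_2x_3 = -J_1(1-t^2)/4}\mathbf{e}(J_2x_2 + J_3x_3).
\end{displaymath}
This is always $O(p^2)$, and it equals $-p$ if exactly one $J_i$ vanishes modulo $p$. Hence $\mathcal{C} \ll p^3$ in all cases, and $\mathcal{C} \ll p^2$ if $p \mid J_1J_2J_3$ but $p \nmid G$.

Now suppose that $p \nmid J := J_1J_2J_3$. Then the last display is $p\sum_{y \neq 0}\mathbf{e}(1/y - Jy(1-t^2)/4)$. We include $t = \pm 1$, which changes $\mathcal{C}$ by $O(p)$. Let $\chi$ be the Legendre symbol and $\mathfrak{g} = \sum_x\mathbf{e}(x^2)$. Evaluating the Gau{\ss} sum in $t$ and putting $z = -Jy/4$, we get
\begin{displaymath}
  \sum_t\sum_{y \neq 0}\mathbf{e}\Bigl(\frac{1}{y} - \frac{Jy(1-t^2)}{4} + \frac{tM}{2}\Bigr) = \chi(-1)\mathfrak{g}\sum_{z \neq 0}\chi(z)\mathbf{e}\Bigl(z + \frac{\Delta}{16z}\Bigr).
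\end{displaymath}
By Sali\'e's evaluation \cite[Lemma 12.4]{IK} the $z$-sum is $\mathfrak{g}W(\Delta; \xi, p)$, and $\chi(-1)\mathfrak{g}^2 = p$. Therefore
\begin{displaymath}
  \mathcal{C} = p^3\delta_{\bj \equiv \mathbf{0}} + p^2\mathbf{e}(-\bd\cdot\bj/2)W(\Delta; \xi, p) + O(p) \qquad (p \nmid J).
\end{displaymath}
Thus $R \ll 1/p$ if $p \nmid JG$, $R \ll 1$ if $p \nmid G$, and $R \ll p$ always. This proves a). For $\bj = \mathbf{0}$ we have $J = P(\bd)^2$, and b) follows as well. \qed

\begin{lemma}\label{sieve}
Let $X, D \geq 1$. For odd squarefree $c \leq X$ let $|a_c| \leq 1$ and $(\xi_c, c) = 1$ be arbitrary. Then
\begin{displaymath}
  \sum_{|\Delta| \leq D}\Bigl|\sum_{c \leq X}a_cW(\Delta; \xi_c, c)\Bigr|^2 \ll (D + X^2)X.
\end{displaymath}
\end{lemma}

\textbf{Proof.} As a function of $\Delta$ modulo $c$, the sum $W(\Delta; \xi, c)$ has Fourier coefficients $c^{-1}\sum_{\nu \,(c)}e((\bar{2}\xi\nu - t\nu^2)/c)$. These vanish unless $(t, c) = 1$, and then they have absolute value $c^{-1/2}$. Now apply the dual form of the large sieve inequality to the fractions $t/c$. \qed\\

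The next lemma is a version of the double large sieve of Bombieri and Iwaniec \cite{BI}.

\begin{lemma}\label{double}
Let $T \geq 1$ and $c \in \NN$. Let $(m_i, x_i)$ and $(m'_j, x'_j)$ be two finite families in $\ZZ\times\RR$ such that the $x_i$ lie in an interval of length $T$, and so do the $x_j'$. Let $\mathcal{N}$ be the number of pairs $(i, \tilde{\imath})$ with $m_i \equiv m_{\tilde{\imath}} \, (c)$ and $|x_i - x_{\tilde{\imath}}| \leq 1/T$, and define $\mathcal{N}'$ analogously. If $|\alpha_i|, |\alpha'_j| \leq 1$, then
\begin{displaymath}
  \sum_{i, j}\alpha_i\alpha'_jS(m_i, m_j', c)e(x_ix_j') \ll cT(\mathcal{N}\mathcal{N}')^{1/2}.
\end{displaymath}
\end{lemma}

\textbf{Proof.} Changing the arguments of the coefficients, we may assume $|x_i|, |x_j'| \leq T/2$. We have
\begin{displaymath}
  e(x_ix'_j) = \frac{\pi x_j'}{\sin(\pi x_j'/T)}\int_{|x - x_i| \leq 1/(2T)}e(xx_j')\,dx.
\end{displaymath}
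Hence the sum equals $\sum_{(a, c) = 1}\int_{-T}^TA_a(x)B_{\bar{a}}(x)dx$, where
\begin{displaymath}
  A_a(x) = \sum_{|x_i - x| \leq 1/(2T)}\alpha_ie\Bigl(\frac{am_i}{c}\Bigr), \qquad B_a(x) = \sum_j\alpha''_je\Bigl(\frac{am_j'}{c} + xx_j'\Bigr)
\end{displaymath}
and $\alpha_j'' \ll T$. We apply Cauchy's inequality and extend to all $a$ modulo $c$. By orthogonality $\sum_a\int|A_a|^2 \leq c\mathcal{N}/T$. Majorizing the interval $[-T, T]$ by a Fej\'er kernel, we find similarly $\sum_a\int_{-T}^T|B_a|^2 \ll cT^3\mathcal{N}'$. \qed

\section{Two counting problems}\label{counting}

Lemma \ref{sieve} is only useful if $\Delta(\bd, \bj)$ does not repeat its values too often. In the notation of the next lemma, a multiplicity of $B^2$ would give no saving.

\begin{lemma}\label{values}
Let $1 \leq H \leq B$ and let $h, j_0$ be integers with $|h|, |j_0| \leq H$. Let $\mathcal{V}$ be the set of $(\bd, \bj) \in \ZZ^6 \cap [-B, B]^6$ with $s(\bd) = h$ and $s(\bj) = j_0$. There is a subset $\mathcal{E} \subseteq \mathcal{V}$ of size $O(B^{4 - 1/400 + \varepsilon})$ such that on $\mathcal{V}\setminus\mathcal{E}$ we have $J_1J_2J_3 \neq 0$ and $1 \leq G \leq B^{1/100}$, and $\Delta$ takes each value $O(HB^{9/5+\varepsilon})$ times. Moreover, only $O(B^{1+\varepsilon})$ points of $\mathcal{V}$ satisfy $\bj \neq \mathbf{0}$ and $G = 0$.
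\end{lemma}

\textbf{Proof.} If $\bj \neq \mathbf{0}$ and $G=0$, then, say, $J_2 = J_3 = 0$. So $\bd$ determines $\bj$, and $|d_1d_2| = |j_3| \leq B$. This proves the last claim.

We use $j_1, j_2, d_2, d_3$ as coordinates on $\mathcal{V}$. A direct computation shows
\begin{equation}\label{square}
  \Delta = y^2 + j_1E,
\end{equation}
where
\begin{displaymath}
\begin{split}
  y &= d_3(j_0 - j_2) - d_2(j_1+j_2),\\
  E &= j_0(h - 2d_2)(h - 2d_3) - hj_2(h - 2d_3) - hj_3(h - 2d_2) - 4j_2j_3 \ll HB^2.
\end{split}
\end{displaymath}
We put a point into $\mathcal{E}$ in each of the following four cases.

(i) $j_1(j_1+j_0)EJ_1J_2J_3 = 0$. There are $O(B^3)$ such points.

(ii) Case (i) does not hold, and one of the four factors of $G$ exceeds $B^{1/400}$. Consider for instance $(J_1, J_2)$. Given $\bd$ and $j_1$, the number $J_1 \neq 0$ has $O(B^{\varepsilon})$ divisors, and each of them confines $j_2$ to one residue class. This gives $O(B^{4 - 1/400+\varepsilon})$ points, and the other factors are treated alike.

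(iii) $|y| \leq B^{19/10}$. By the divisor bound each value of $y$ is taken $O(B^{2+\varepsilon})$ times, so there are $O(B^{39/10+\varepsilon})$ such points.

(iv) The value of $y$ is unchanged when some non-zero integer vector $(u_1, u_2, u_3)$ of length at most $B^{3/10}$ is added to $(j_2, d_2, d_3)$. For a given vector this prescribes the value of the non-zero linear form $u_1(d_2+d_3) + (u_2+u_3)j_2 + u_2j_1$. Hence there are $O(B^{39/10})$ such points.

Now fix $\Delta$ and consider points outside $\mathcal{E}$. By \eqref{square} we have $y^2 = \Delta + O(HB^3)$, so by (iii) there are $O(HB^{11/10})$ choices for $y$. By (i) and the divisor bound there are then $O(B^{\varepsilon})$ choices for $j_1$ and $E$.

With these values fixed, $(j_2, d_2, d_3)$ lies on two quadrics. The one given by $y$ is irreducible, since $j_0 - j_2$ and $j_1+j_2$ are coprime polynomials in $j_2$ by (i). The one given by $E$ is different, since its equation contains $j_2^2$. Their intersection therefore consists of at most four irreducible curves of degree at most four. By \cite{BP, Pi}, an irreducible affine curve of degree $m$ has $O(B^{1/m+\varepsilon})$ integer points in our box, uniformly in its coefficients. Hence the components other than lines contribute $O(B^{1/2+\varepsilon})$. If a line contains a point outside $\mathcal{E}$, then by (iv) its integer points are more than $B^{3/10}$ apart, so it contributes $O(B^{7/10})$. This proves the lemma. \qed\\

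The second lemma is needed for the diagonal. It uses a parametrization of a type that goes back at least to Vaughan and Wooley \cite{VW}.

\begin{lemma}\label{paucity}
Let $\ell \in \NN$ and $1 \leq H \ll N^{1/2+\varepsilon}$. Consider the tuples of integers $n_1, \ldots, n_6 \asymp N$ with $|n_i - n_j| \leq H$ in which some entry differs from all the others. The number of those with $\EE[\XX(\ell^2)\XX(n_1)\cdots\XX(n_6)] \neq 0$ is
\begin{displaymath}
  \ll \ell^{O(1)}N^{1+\varepsilon}(H + H^2N^{-1/5}).
\end{displaymath}
\end{lemma}

\textbf{Proof.} Put $n_0 = \ell^2$. Each application of the Hecke relation cancels common factors in pairs. Hence, if the expectation is non-zero, there are positive integers $b_{ij} = b_{ji}$ with $n_i = \prod_{j \neq i}b_{ij}$ for $0 \leq i \leq 6$.

We relabel so that $n_1$ differs from $n_2, \ldots, n_6$, and $b_{12}$ is the largest of $b_{12}, \ldots, b_{16}$. Since $b_{12} \mid n_1 - n_2$, we have $(N/\ell^2)^{1/5} \ll b_{12} \leq H$. Let $x_i = \prod_{j > i}b_{ij} \ll N$. Then $x_6 = 1$, $x_1 \gg N/\ell^2$ and $x_1\cdots x_5 \leq (n_1\cdots n_6)^{1/2}$. Consequently
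\begin{displaymath}
  x_2x_3x_4x_5 \ll \ell^2N^2, \qquad \frac{N}{\ell^2H} \ll x_2 \ll \ell N^{4/5}.
\end{displaymath}
In particular, the product of any two of $x_2, \ldots, x_5$ is $O(\ell^4N^{9/5})$.

We restrict to dyadic ranges $x_i \asymp X_i$ and choose $n_1, \ldots, n_6$ in turn. Given the earlier entries, the $b_{ji}$ with $j < i$ can be chosen in $O((\ell N)^{\varepsilon})$ ways, and then $x_i$ in $O(1 + X_iH/N)$ ways. The total is
\begin{displaymath}
  \ll (\ell N)^{\varepsilon}N\prod_{i=2}^5\Bigl(1 + \frac{X_iH}{N}\Bigr) \ll \ell^{O(1)}N^{1+\varepsilon}\Bigl(H + \frac{H^2}{N^{1/5}} + \frac{H^3}{N}\Bigr),
\end{displaymath}
as required. \qed

\section{The main transformation}\label{main}

For admissible $(h, V)$ and $\ell \in \NN$ let
\begin{displaymath}
  \mathcal{M}(\ell) = \frac{2}{K}\sum_{k \text{ even}}w\Bigl(\frac{\kappa}{K}\Bigr)\frac{2\pi^2}{\kappa}\sum_{f \in \mathcal{B}_k}\frac{\lambda_f(\ell^2)}{L_f}Q_f(h, V),
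\end{displaymath}
and define the random variable
\begin{displaymath}
  \mathcal{Q}(V) = \frac{4\pi}{3\sqrt{3}}\Bigl(\frac{\LL}{\zeta(2)}\Bigr)^3\int_0^{\infty}V(u)du + \frac{V(0)}{9}\sum_{n \geq 1}\frac{\XX(n)^6}{n^2}.
\end{displaymath}

\begin{prop}\label{twist}
Let $\eta > 0$ be a sufficiently small absolute constant. For $\ell \leq K^{\eta^3}$ we have
\begin{displaymath}
  \mathcal{M}(\ell) = \delta_{h=0}\,\EE[\XX(\ell^2)\mathcal{Q}(V)] + O(K^{-\eta^2/5}).
\end{displaymath}
\end{prop}

We first deduce Theorem \ref{thm1}. The case $\ell = 1$, $h = 0$, $V = V^{\ast}$ shows that $Q_f^{\ast}$ is $O(K^{\varepsilon})$ on average. Hence the error term in Lemma \ref{unfold} contributes $O(K^{\varepsilon - 1/2})$.

In the main term of that lemma we replace $L_f^{-2}$ by the sum in Lemma \ref{approx} with $\Lambda = K^{\eta^3}$. The non-exceptional forms produce an error $O(K^{\varepsilon}\Lambda^{-\eta_0})$. Since $Q_f^{\ast} \ll K^{5/6+\varepsilon}$, the exceptional ones produce $O(\Lambda K^{\varepsilon - 1/15})$. We now apply Proposition \ref{twist}, with total error $O(\Lambda K^{\varepsilon - \eta^2/5})$, and then the second part of Lemma \ref{approx}. As $12 = 2\pi^2/\zeta(2)$, the average in Theorem \ref{thm1} equals
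\begin{displaymath}
  \frac{\pi^5}{4\sqrt{3}\,\zeta(2)}\EE\bigl[\LL^{-2}\mathcal{Q}(V_0)\bigr] + O(K^{-\delta})
\end{displaymath}
for some absolute $\delta > 0$. By \eqref{L2} the main term is
\begin{displaymath}
  \frac{\pi^6}{36\,\zeta(2)^3}\int_{\Gamma\backslash\HH}\psi\,d\mu + \frac{\pi^3}{6\sqrt{3}}\,\psi(\infty)\,\EE\Bigl[\LL^{-2}\sum_{n}\frac{\XX(n)^6}{n^2}\Bigr].
\end{displaymath}
The first constant is $6$. By independence the last expectation is the Euler product in the definition of $C$. This proves Theorem \ref{thm1}.\\

We turn to Proposition \ref{twist}, where we may assume that $V$ is real. From now on $\bn, \bn'$ are triples with $s(\bn') = s(\bn) + h$, and we abbreviate
\begin{displaymath}
  s = s(\bn), \quad P = P(\bn), \quad P' = P(\bn'), \quad \tau = K(\theta(\bn) + \theta(\bn')).
\end{displaymath}
We apply \eqref{hecke} to $\bn$ and $\bn'$, combine $\lambda_f(\ell^2)$ with $\lambda_f(P/g^2)$ by the Hecke relation, and use \eqref{pet}. Since the $\XX(n)$ satisfy the same relations and are orthonormal, we obtain $\mathcal{M}(\ell) = \mathcal{D} + \mathcal{O}$ with
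\begin{equation}\label{defD}
  \mathcal{D} = \frac{2}{K}\sum_{k \text{ even}}w\Bigl(\frac{\kappa}{K}\Bigr)\sum_{\bn, \bn'}\EE\Bigl[\XX(\ell^2)\prod_{i=1}^3\XX(n_i)\XX(n_i')\Bigr]\frac{e^{-\kappa\tau/K}}{s^2}V\Bigl(\frac{s}{\kappa}\Bigr)
\end{equation}
and
\begin{equation}\label{defO}
  \mathcal{O} = \frac{4\pi}{K}\sum_{\bg, \bg'}\mu(g_0)\mu(g_0')\sum_{b \mid \ell^2}\sum_{c \geq 1}\sideset{}{^{\flat}}\sum_{\bn, \bn'}\frac{1}{cs^2}S\Bigl(\frac{\ell^2P}{b^2g^2}, \frac{P'}{g'^2}, c\Bigr)\mathcal{J}\Bigl(\frac{4\pi\sqrt{PP'}}{q}\Bigr).
\end{equation}
Here $q = bcgg'/\ell$, the symbol $\flat$ indicates the conditions
\begin{equation}\label{flat}
  (g/g_i) \mid n_i, \qquad (g'/g_i') \mid n_i' \quad (i = 1, 2, 3), \qquad b \mid P/g^2,
\end{equation}
and
\begin{equation}\label{defJ}
  \mathcal{J}(x) = \sum_{k \text{ even}}i^{-k}v\Bigl(\frac{\kappa}{K}\Bigr)J_{\kappa}(x), \qquad v(u) = w(u)V\Bigl(\frac{s}{Ku}\Bigr)e^{-u\tau}.
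\end{equation}

\section{The contribution of the diagonal}\label{diagonal}

In this section we show
\begin{equation}\label{diag}
  \mathcal{D} = \delta_{h=0}\,\EE[\XX(\ell^2)\mathcal{Q}(V)] + O(\ell^{O(1)}K^{\varepsilon - 1/40}).
\end{equation}
We treat each $k$ in \eqref{defD} separately. The terms with $\tau > K^{\varepsilon}$ are negligible. In a dyadic range $s \asymp N \ll K$, the six variables then lie within $H = NK^{\varepsilon-1/2}$ of each other by \eqref{close}; recall that $N \asymp K$ if $h \neq 0$. Each term is $O(K^{\varepsilon}N^{-2})$.

The terms in which all six variables coincide occur only for $h=0$. They contribute
\begin{displaymath}
  \frac{V(0)}{9}\sum_n\frac{\EE[\XX(\ell^2)\XX(n)^6]}{n^2} + O(K^{\varepsilon-1}),
\end{displaymath}
which is the second part of $\mathcal{Q}(V)$. For all other terms $H \geq 1$.

By Lemma \ref{paucity}, the terms in which some variable differs from all the others contribute $O(\ell^{O(1)}K^{\varepsilon - 1/5})$. There are $O(NH)$ terms with exactly two distinct values. There are also $O(NH)$ terms that have the shape $\bn = (x, x, z)$, $\bn' = (y, y, z)$ up to permutations, because $2y = 2x+h$. These two types contribute $O(K^{\varepsilon-1/2})$. In the remaining terms $\bn$ has distinct entries and $\bn'$ is one of its six permutations, so $h = 0$. Their sum is
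\begin{displaymath}
  6\sum_{\bn \text{ distinct}}\Xi(\bn)\sum_{d_i \mid n_i}\EE\bigl[\XX(\ell^2)\XX(d_1^2)\XX(d_2^2)\XX(d_3^2)\bigr], \qquad \Xi(\bn) = \frac{e^{-2\kappa\theta(\bn)}}{s^2}V\Bigl(\frac{s}{\kappa}\Bigr).
\end{displaymath}

Let $D = K^{1/20}$. The expectation vanishes unless $d_1 \mid \ell d_2d_3$, and then $d_1 \leq \ell(n_1, n_2)(n_1, n_3)$. So if some $d_i$ exceeds $D$, two entries of $\bn$ have a common factor $m \geq (D/\ell)^{1/2}$. The number of such $\bn$ with distinct entries is $\ll \sum_m(N/m)(H/m)H \ll NH^2(\ell/D)^{1/2}$. Hence we may assume $d_i \leq D$, at the cost of $O(\ell^{1/2}K^{\varepsilon - 1/40})$.

Next we discard $s \leq K^{9/10}$ and then drop the condition that the entries are distinct. Both steps cost $O(K^{\varepsilon - 1/10})$. In the remaining range $\Xi$ varies on a scale of at least $K^{2/5-\varepsilon}$. Comparing sum and integral gives
\begin{displaymath}
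  \sum_{\substack{s > K^{9/10}\\ d_i \mid n_i}}\Xi(\bn) = \frac{1}{d_1d_2d_3}\Bigl(\int_{\RR_{>0}^3}\Xi(\bn)d\bn + O(K^{\varepsilon-1/10})\Bigr).
\end{displaymath}
By Dirichlet's integral and Stirling's formula,
\begin{displaymath}
  \int_{\RR_{>0}^3}\Xi(\bn)d\bn = \frac{27^{\kappa}\Gamma(k)^3}{\Gamma(3k)}\,\kappa\int_0^{\infty}V(u)du = \frac{2\pi}{9\sqrt{3}}\int_0^{\infty}V(u)du + O\Bigl(\frac{1}{K}\Bigr).
\end{displaymath}
Finally, \eqref{L2} and Cauchy's inequality give
\begin{displaymath}
  \EE\Bigl[\XX(\ell^2)\Bigl(\sum_{d \leq D}\frac{\XX(d^2)}{d}\Bigr)^3\Bigr] = \EE\Bigl[\XX(\ell^2)\Bigl(\frac{\LL}{\zeta(2)}\Bigr)^3\Bigr] + O(K^{\varepsilon}D^{-1/2}),
\end{displaymath}
and \eqref{diag} follows.

\section{The weight functions}\label{weights}

The first part of the following lemma is a variant of a well-known formula, cf.\ \cite[Lemma 5.8]{Iw}. The second part will remove the zero frequency.

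\begin{lemma}\label{bessel}
Let $v$ be a real smooth function with support in $[1,2]$ and bounded derivatives, and define $\mathcal{J}$ by the first formula in \eqref{defJ}. There is a smooth function $\mathcal{A}$, depending linearly on $v$ and vanishing for $x \leq K^{2-\varepsilon}$, such that
\begin{displaymath}
  \mathcal{J}(x) = \Re\bigl(e^{ix}\mathcal{A}(x)\bigr) + O_A\bigl(K^{-A}\min(1, x^2)\bigr), \qquad x^{\nu}\mathcal{A}^{(\nu)}(x) \ll_{\nu} K^{1+\nu\varepsilon}x^{-1/2}.
\end{displaymath}
Moreover, uniformly in $\rho \geq 1$ and $K^2 \leq x_0 \leq K^3$ we have
\begin{equation}\label{weber}
  \Re\int_0^{x_0}\mathcal{A}(x)e^{i(1-\rho)x}\frac{dx}{x} \ll Kx_0^{-1/2}.
\end{equation}
\end{lemma}

\textbf{Proof.} For $x \leq 1$ the power series of $J_{\kappa}$ suffices. Let $\hat{v}(t) = \int v(u)e(ut)du$. The function $-\sin(\pi\kappa/2)$ equals $i^{-k}$ for even $k$ and vanishes for odd $k$. The representation $J_{\kappa}(x) = \int_{-1/2}^{1/2}e(\kappa t)e^{-ix\sin 2\pi t}dt$ and Poisson summation therefore give
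\begin{displaymath}
  \mathcal{J}(x) = -\int_{\RR}\hat{v}(t)\sin\Bigl(x\cos\frac{2\pi t}{K}\Bigr)dt = \Re\Bigl(ie^{ix}\int_{\RR}\hat{v}(t)e^{-2ix\sin^2(\pi t/K)}dt\Bigr).
\end{displaymath}

If $x \leq 2K^{2-\varepsilon}$, the $\nu$-th derivative in $t$ of the last exponential is $O(K^{-\nu\varepsilon/2}(1+|t|)^{\nu})$. All moments of $\hat{v}$ vanish, so by Taylor's formula the integral is negligible.

If $x \geq K^{2-\varepsilon}$, we restrict smoothly to $|t| \leq K/4$ with a negligible error and substitute $u = (K/\pi)\sin(\pi t/K)$. By Parseval's identity the integral becomes
\begin{displaymath}
  \int_{\RR}\phi(u)e^{-2\pi^2ixu^2/K^2}du = \frac{K}{(2\pi ix)^{1/2}}\int_{\RR}\hat{\phi}(y)e^{iK^2y^2/(2x)}dy,
\end{displaymath}
where $\phi$ is independent of $x$ and lies in a bounded subset of the Schwartz space. We obtain $\mathcal{A}$ by multiplying this by $i$ and a smooth cutoff at $x \asymp K^{2-\varepsilon}$.

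For $\rho \geq 1$ and odd $\kappa$ we have \cite[Section 13.42]{Wa}
\begin{displaymath}
  \int_0^{\infty}J_{\kappa}(x)\cos(\rho x)\frac{dx}{x} = \frac{\cos(\pi\kappa/2)}{\kappa(\rho + \sqrt{\rho^2-1})^{\kappa}} = 0.
\end{displaymath}
Since $J_{\kappa}(x) \ll x^{-1/2}$ for $x \geq 2\kappa$, it follows that $\int_0^{x_0}\mathcal{J}(x)\cos(\rho x)dx/x \ll Kx_0^{-1/2}$. Up to a negligible error, twice this integral equals
\begin{displaymath}
  \Re\int_0^{x_0}\mathcal{A}(x)\bigl(e^{i(1-\rho)x} + e^{i(1+\rho)x}\bigr)\frac{dx}{x}.
\end{displaymath}
One integration by parts shows that the second exponential contributes $O(K^{-1})$. This proves \eqref{weber}. \qed\\

We insert Lemma \ref{bessel} into \eqref{defO}. We localize $s \asymp N \ll K$ by a smooth dyadic partition of unity $w_1(s/N)$. With a negligible error we also insert $w_2(\tau/K^{\varepsilon})$, where $w_2$ is real, smooth, equal to $1$ on $[0, 1]$ and zero on $[2, \infty)$. This gives
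\begin{equation}\label{OT}
  \mathcal{O} = \Re\sum_N\sum_{\bg, \bg'}\mu(g_0)\mu(g_0')\sum_{b \mid \ell^2}\sum_{c}\mathcal{T}(c) + O(K^{-1}),
\end{equation}
where
\begin{displaymath}
\begin{split}
  \mathcal{T}(c) &= \frac{4\pi}{Kc}\sideset{}{^{\flat}}\sum_{\bn, \bn'}S\Bigl(\frac{\ell^2P}{b^2g^2}, \frac{P'}{g'^2}, c\Bigr)e\Bigl(\frac{2\sqrt{PP'}}{q}\Bigr)U, \\
  U &= \frac{1}{s^2}\mathcal{A}\Bigl(\frac{4\pi\sqrt{PP'}}{q}\Bigr)w_1\Bigl(\frac{s}{N}\Bigr)w_2\Bigl(\frac{\tau}{K^{\varepsilon}}\Bigr).
\end{split}
\end{displaymath}
As $27\sqrt{PP'} = (s(s+h))^{3/2}e^{-\tau/K}$, the weight $U$ is a function of $s$, $\tau$ and $q$ only, and it makes sense for $\tau \geq -1$. The function $v$ in \eqref{defJ} has bounded derivatives in $u$, $\log s$ and $\tau$. Hence by linearity
\begin{equation}\label{boundU}
  (s\partial_s)^{\nu_1}\partial_{\tau}^{\nu_2}(q\partial_q)^{\nu_3}U \ll K^{1+\varepsilon}q^{1/2}N^{-7/2}
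\end{equation}
for fixed $\nu_1, \nu_2, \nu_3$. Furthermore $U$ vanishes unless
\begin{equation}\label{range}
  q \ll N^3K^{\varepsilon-2}, \qquad \text{and hence} \qquad cgg' \ll \ell N^3K^{\varepsilon-2}.
\end{equation}

\section{Estimating character sums}\label{off}

In view of \eqref{diag} it remains to show that $\mathcal{O} \ll K^{-\eta^2/5}$. We put
\begin{displaymath}
  Y = K^{\eta}, \qquad Z = K^{\eta^2}.
\end{displaymath}
All exponents $O(1)$ below are independent of $\eta$, and $\varepsilon$ is small in terms of $\eta$.

\subsection{A bound for each modulus}

We claim that
\begin{equation}\label{each}
  \mathcal{T}(c) \ll \frac{\ell^{O(1)}K^{\varepsilon-1}}{(gg')^{1/4}}\Bigl(1 + \frac{K^{1/2}}{cgg'}\Bigr).
\end{equation}
We may restrict to $\theta(\bn), \theta(\bn') \leq 2K^{\varepsilon-1}$. For fixed $s$ we separate $\bn$ and $\bn'$ in $U$ by Fourier inversion in $\tau$, which by \eqref{boundU} costs a factor $K^{\varepsilon}$. Then we apply Lemma \ref{double} to the points $(2P/q)^{1/2}$ and $(2P'/q)^{1/2}$. We can take $T \asymp K^{\varepsilon-1}(N^3/q)^{1/2}$, which may be assumed to be at least $1$ by \eqref{range}. Cauchy's inequality in $s$ gives
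\begin{equation}\label{TN}
  \mathcal{T}(c) \ll K^{\varepsilon-1}N^{-2}(\mathcal{N}\mathcal{N}')^{1/2}.
\end{equation}
Here, with $H = NK^{\varepsilon-1/2}$ and $a_i = g/g_i$, the number $\mathcal{N}$ counts pairs $\bn, \tilde{\bn}$ such that $a_i$ divides $n_i$ and $\tilde{n}_i$, the entries of each triple differ by at most $H$, and
\begin{displaymath}
  s(\bn) = s(\tilde{\bn}) \asymp N, \qquad P(\bn) - P(\tilde{\bn}) \ll qK, \qquad \ell^2\,\frac{P(\bn) - P(\tilde{\bn})}{g^2} \equiv 0 \pmod c.
\end{displaymath}
The number $\mathcal{N}'$ is defined in the same way with $\bg'$.

We group the pairs into classes under simultaneous translation by $t(g, g, g)$, $t \in \ZZ$. Say $a_1$ is the largest of the $a_i$. Then $a_1 \geq g^{2/3}$, $a_ia_j \geq g$ for $i \neq j$, and $a_1a_2a_3 \geq g^2$. By \eqref{range} we also have $g \ll \ell K^{\varepsilon}H^2$. Hence the number of choices for $\bn$ modulo translation is
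\begin{displaymath}
  \ll \frac{g}{a_1}\Bigl(1 + \frac{H}{a_2}\Bigr)\Bigl(1 + \frac{H}{a_3}\Bigr) \ll g^{1/3} + H + \frac{H^2}{g} \ll \frac{\ell K^{\varepsilon}H^2}{g^{1/2}}.
\end{displaymath}

Let $\sigma_2$ be the second elementary symmetric polynomial and $m = (\sigma_2(\bn) - \sigma_2(\tilde{\bn}))/g$. Under translation the integer $(P(\bn) - P(\tilde{\bn}))/g^2$ changes by $tm$, so $m$ is an integer that is constant on each class. The identity $27P = 9s\sigma_2 - 2s^3 + \prod_i(3n_i - s)$ shows that
\begin{displaymath}
  m \ll M := \frac{qK + H^3}{gN}.
\end{displaymath}
The expression $s^2 - 3\sigma_2$ is a positive definite binary form in the differences of the entries. Hence $\bn$ and $m$ determine $\tilde{\bn}$ up to $O(K^{\varepsilon})$ choices.

By \eqref{range} we have $cg \ll \ell K^{\varepsilon}N$. So a class contains $O(\ell K^{\varepsilon}N/g)$ of our pairs if $m = 0$, and $O(\ell K^{\varepsilon}(\ell^2m, c)N/(cg))$ of them otherwise. Summing over $m$, we arrive at
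\begin{displaymath}
  \mathcal{N} \ll \ell^{O(1)}K^{\varepsilon}\frac{NH^2}{g^{3/2}}\Bigl(1 + \frac{M}{c}\Bigr) \ll \ell^{O(1)}K^{\varepsilon}\frac{N^2g'}{g^{3/2}}\Bigl(1 + \frac{K^{1/2}}{cgg'}\Bigr).
\end{displaymath}
The same bound with $g$ and $g'$ interchanged holds for $\mathcal{N}'$, and \eqref{each} follows from \eqref{TN}.\\

Write $c = c_0c_1$, where $c_1$ is the product of the primes $p \nmid 2\ell gg'$ that divide $c$ exactly once. By Rankin's trick, the number of $c \leq X$ with $c_0 > Z$ is $O(K^{\varepsilon}XZ^{-1/2})$. Summing \eqref{each} over the range \eqref{range}, we conclude that the terms in \eqref{OT} which violate one of the conditions
\begin{equation}\label{good}
  N \geq K/Z, \qquad gg' \leq Z, \qquad c_0 \leq Z, \qquad c > K/Y
\end{equation}
contribute
\begin{equation}\label{bad}
  \ll \ell^{O(1)}K^{\varepsilon}Z^{-1/4}.
\end{equation}

\subsection{Poisson summation}

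We fix one of the $Z^{O(1)}$ choices of $N, \bg, \bg', b, c_0$ allowed by \eqref{good}, and put
\begin{displaymath}
  r_0 = bc_0gg', \qquad r_1 = 2\ell^2bgg', \qquad r = r_0r_1/\ell.
\end{displaymath}
Then $c_1$ runs over the squarefree numbers that exceed $K/(Yc_0)$ and are coprime to $r$. We write $A \preccurlyeq B$ for $A \ll Y^{O(1)}B$, so that $K \preccurlyeq c_1 \preccurlyeq K$.

Let $\bn' = \bn + \bd$, where $s(\bd) = h$ and $d_i \ll K^{1/2+\varepsilon}$. We split off the factor $e((P+P')/q)$ from the exponential in $\mathcal{T}(c)$ and set
\begin{displaymath}
  \Phi(\bn) = U\, e\Bigl(-\frac{(\sqrt{P} - \sqrt{P'})^2}{q}\Bigr).
\end{displaymath}
With $\xi \equiv \ell\bar{r}_0 \pmod{c_1}$, the Chinese remainder theorem gives
\begin{displaymath}
  \mathcal{T}(c_0c_1) = \frac{4\pi}{Kc_0c_1}\sum_{\bd}\sum_{\bn \in \ZZ^3}\alpha(\bn)\,S(\xi P, \xi P', c_1)\,e\Bigl(\frac{\xi(P+P')}{c_1}\Bigr)\Phi(\bn),
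\end{displaymath}
where
\begin{displaymath}
  \alpha(\bn) = S\Bigl(\bar{c}_1\frac{\ell^2P}{b^2g^2}, \bar{c}_1\frac{P'}{g'^2}, c_0\Bigr)e\Bigl(\frac{\ell\bar{c}_1(P+P')}{r_0}\Bigr)
\end{displaymath}
if \eqref{flat} holds, and $\alpha(\bn) = 0$ otherwise. Here we used that, for units $u, u'$, the sum $S(uP, u'P', c_1)$ depends on them only through $uu'$. The function $\alpha$ has period $r$ in each variable.

Next we examine $\Phi$. It is $\preccurlyeq K^{-2}$ by \eqref{boundU}, and it is supported in $K \preccurlyeq s \ll K$, $n_i - s/3 \preccurlyeq K^{1/2}$. Regard it as a function of the rescaled variables $s/K$, $(n_i - s/3)/K^{1/2}$ and $c_1/K$. By Taylor's formula, $K\theta(\bn)$ and $K\theta(\bn')$ have derivatives of order $\nu$ of size $Y^{O(\nu+1)}$ in these variables. The same then holds for the phase
\begin{displaymath}
  \frac{(\sqrt{P} - \sqrt{P'})^2}{q} = \frac{s^3}{27K^2q}\Bigl(Ke^{-\theta(\bn)} - K\Bigl(1 + \frac{h}{s}\Bigr)^{3/2}e^{-\theta(\bn')}\Bigr)^2,
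\end{displaymath}
and hence for $K^2\Phi$. Put
\begin{displaymath}
  I(\bd, \bj; c_1) = \int_{\RR^3}\Phi(\bn)e\Bigl(-\frac{\bj\cdot\bn}{rc_1}\Bigr)d\bn.
\end{displaymath}
We integrate by parts in the coordinate directions and in the direction $(1,1,1)$. This shows that the terms below are negligible unless
\begin{equation}\label{dual}
  j_i \preccurlyeq K^{1/2}, \qquad s(\bj) \preccurlyeq 1.
\end{equation}
In this range $\bj\cdot\bn \preccurlyeq K$ on the support of $\Phi$, and therefore
\begin{equation}\label{boundI}
  I \preccurlyeq 1, \qquad c_1\frac{\partial I}{\partial c_1} \preccurlyeq 1.
\end{equation}

We apply Poisson summation in $\bn$ modulo $rc_1$. Since $\bar{r} \equiv \xi\bar{r}_1 \pmod{c_1}$, we obtain
\begin{equation}\label{poisson}
  \mathcal{T}(c_0c_1) = \frac{4\pi}{Kc_0c_1^4}\sum_{\bd}\sum_{\bj \in \ZZ^3}\hat{\alpha}(\bd, \bj; c_1)\,\mathcal{C}(\bd, \bar{r}_1\bj; \xi, c_1)\,I(\bd, \bj; c_1),
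\end{equation}
where
\begin{displaymath}
  \hat{\alpha}(\bd, \bj; c_1) = \frac{1}{r^3}\sum_{\bn\,(r)}\alpha(\bn)e\Bigl(\frac{\bar{c}_1\,\bj\cdot\bn}{r}\Bigr).
\end{displaymath}
The quantity $\hat{\alpha}$ is bounded by $c_0$ and depends on $c_1$ only modulo $r$. It turns into its complex conjugate when $c_1$ is replaced by $-c_1$.

\subsection{The non-zero frequencies}

Let $\mathcal{S}^{\ast}$ be the sum over $c_1$ of the terms with $\bj \neq \mathbf{0}$ in \eqref{poisson}. The substitution $\bn \mapsto \bar{r}_1\bn$ shows that
\begin{displaymath}
  \mathcal{C}(\bd, \bar{r}_1\bj; \xi, c_1) = \mathcal{C}(r_1\bd, r_1\bj; \xi\bar{r}_1^3, c_1).
\end{displaymath}
By \eqref{dual} we may fix $s(\bj)$. We apply Lemma \ref{values} to the points $(r_1\bd, r_1\bj)$, with $B = Y^{O(1)}K^{1/2}$ and $H \preccurlyeq 1$. In this subsection $\Delta$, $G$ and $J_i$ refer to these points. By \eqref{boundI}, each term of $\mathcal{S}^{\ast}$ is $\preccurlyeq K^{-3}|\mathcal{C}|/c_1^2$.

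By Lemma \ref{salie}a), the sum of $|\mathcal{C}|/c_1^2$ over $c_1$ is $\preccurlyeq K$ if $G \neq 0$, and $\preccurlyeq K^2$ if $G = 0$. Hence the points with $G = 0$ contribute $\preccurlyeq K^{-1/2}$, and the other points of $\mathcal{E}$ contribute $\preccurlyeq K^{-1/800}$.

For the remaining points $G \preccurlyeq K^{1/200}$. We insert the formula of Lemma \ref{salie}a), writing $c_1 = c_2c_3$. Let $C_2 = K^{1/60}$. Since $J_1J_2J_3 \neq 0$, the terms with $c_2 > C_2$ contribute
\begin{displaymath}
  \preccurlyeq K^{-3}\sum_{\bd, \bj}G^2\sum_{c_2 > C_2}\frac{(c_2, J_1J_2J_3)}{c_2}\cdot\frac{K}{c_2} \preccurlyeq \frac{K^{1/100}}{C_2} = K^{-1/150}.
\end{displaymath}

Now let $c_2 \leq C_2$. By reciprocity, the exponential in Lemma \ref{salie}a) equals
\begin{displaymath}
  e\Bigl(-\frac{\overline{2r}\,\bd\cdot\bj}{c_1}\Bigr) = e\Bigl(\frac{\bar{c}_1\,\bd\cdot\bj}{2r}\Bigr)e\Bigl(-\frac{\bd\cdot\bj}{2rc_1}\Bigr).
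\end{displaymath}
We split $c_3$ into residue classes modulo $2rc_2$. On each class the first factor on the right, $\hat{\alpha}$ and $R$ are constant, and their product is $\preccurlyeq G$. The second factor and $I/c_1^2$ are removed by partial summation, using \eqref{boundI} and $\bd\cdot\bj \preccurlyeq K$. These bounds are uniform in $\bd$ and $\bj$. So we are left with sums
\begin{displaymath}
  \sum_{(r_1\bd, r_1\bj) \notin \mathcal{E}}\Bigl|\sum_{c_3 \leq X}a_{c_3}W(\Delta; \xi_{c_3}, c_3)\Bigr|,
\end{displaymath}
where $X \preccurlyeq K$, the coefficients $|a_{c_3}| \leq 1$ and the units $\xi_{c_3}$ do not depend on $\bd, \bj$.

There are $\preccurlyeq K^2$ points, we have $\Delta \preccurlyeq K^2$, and each value of $\Delta$ occurs $\preccurlyeq K^{9/10}$ times. By Cauchy's inequality and Lemma \ref{sieve}, the last display is
\begin{displaymath}
  \preccurlyeq \bigl(K^2\cdot K^{9/10}\bigr)^{1/2}K^{3/2} = K^{3 - 1/20}.
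\end{displaymath}
Hence the terms with $c_2 \leq C_2$ contribute $\preccurlyeq C_2^2K^{1/200 - 1/20} \leq K^{-1/100}$. Altogether
\begin{equation}\label{nonzero}
  \mathcal{S}^{\ast} \ll Y^{O(1)}K^{-1/800}.
\end{equation}

\subsection{The zero frequency}

Let $\mathcal{S}^0$ be the sum over $c_1$ of the terms with $\bj = \mathbf{0}$ in \eqref{poisson}. By Lemma \ref{salie}b),
\begin{displaymath}
  \mathcal{S}^0 = \frac{4\pi}{Kc_0}\sum_{\bd}\sum_{c_2, c_3}\varpi(c_3)\frac{I(\bd, \mathbf{0}; c_2c_3)}{c_2c_3}, \qquad \varpi(c_3) = \hat{\alpha}(\bd, \mathbf{0}; c_2c_3)R_0(\bd; \ell\overline{r_0c_3}, c_2).
\end{displaymath}
There are $O(K^{1+\varepsilon})$ values of $\bd$. By trivial estimates, those with $P(\bd) = 0$ contribute $\preccurlyeq K^{-1/2}$. For the others, the terms with $c_2 > C_2$ contribute $\preccurlyeq 1/C_2$.

Fix $\bd$ with $P(\bd) \neq 0$ and $c_2 \leq C_2$. Then $\varpi$ is a function on the reduced residue classes modulo $rc_2$. It satisfies $\varpi(-c_3) = \overline{\varpi(c_3)}$, so its mean value is real. The squarefree numbers up to $x$ have the same density in each reduced class, with an error $O(x^{1/2})$. Partial summation therefore gives
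\begin{displaymath}
  \sum_{c_3}\varpi(c_3)\frac{I(\bd, \mathbf{0}; c_2c_3)}{c_2c_3} = \mathfrak{s}\int_{K/(Yc_0)}^{\infty}I(\bd, \mathbf{0}; y)\frac{dy}{y} + O\Bigl(Y^{O(1)}\frac{c_2^{1/2}}{K^{1/2}}\Bigr)
\end{displaymath}
with a \emph{real} number $\mathfrak{s} \ll c_0c_2^{\varepsilon-2}(c_2, P(\bd))$. The error terms contribute $\preccurlyeq C_2^{3/2}K^{-1/2}$ to $\mathcal{S}^0$.

In the main term we insert the definition of $I$ and integrate over $y$ first. Put $x = 4\pi\sqrt{PP'}/q$ with $q = r_0y/\ell$. Then
\begin{displaymath}
  \Phi(\bn) = \frac{1}{s^2}w_1\Bigl(\frac{s}{N}\Bigr)w_2\Bigl(\frac{\tau}{K^{\varepsilon}}\Bigr)\mathcal{A}(x)e^{i(1-\rho)x}, \qquad \rho = \frac{P+P'}{2\sqrt{PP'}} \geq 1.
\end{displaymath}
The range of $y$ corresponds to $0 < x < x_0$, where $K^2YZ^{-O(1)} \ll x_0 \ll K^2YZ^{O(1)}$. Thus \eqref{weber} applies. As the $\bn$-integral runs over a set of volume $O(K^{2+\varepsilon})$, we find
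\begin{displaymath}
  \Re\int_{K/(Yc_0)}^{\infty}I(\bd, \mathbf{0}; y)\frac{dy}{y} \ll Z^{O(1)}Y^{-1/2}.
\end{displaymath}
Summing over $c_2$ and $\bd$, we conclude that
\begin{equation}\label{zero}
  \Re\,\mathcal{S}^0 \ll Z^{O(1)}Y^{-1/2} + Y^{O(1)}K^{-1/60}.
\end{equation}

Combining \eqref{OT}, \eqref{bad}, \eqref{nonzero} and \eqref{zero}, we obtain
\begin{displaymath}
  \mathcal{O} \ll \ell^{O(1)}K^{\varepsilon}Z^{-1/4} + Z^{O(1)}Y^{-1/2} + Y^{O(1)}K^{-1/800}.
\end{displaymath}
For $\ell \leq K^{\eta^3}$ and $\eta$ sufficiently small this is $O(K^{-\eta^2/5})$. Together with \eqref{diag} this proves Proposition \ref{twist}, and with it Theorem \ref{thm1}.

\end{document}
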